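\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\sR}{{}^{*}\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mg}[1]{\lVert #1\rVert}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{A sharp $(p,q)$-theorem for $k$-transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52A35}

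\begin{abstract}
We prove a $(p,q)$-theorem for $k$-transversals to arbitrary convex sets in $\R^d$, for every $0\le k\le d-1$. If among any $p$ members of a finite family some $(k+1)(d-k)+1$ have a $k$-transversal, then the family can be pierced by a bounded number of flats of dimension $\lceil kd/(k+1)\rceil$. This dimension is best possible for all $k$ and $d$. The extreme cases are the theorems of Alon--Kleitman ($k=0$) and Alon--Kalai ($k=d-1$), and for line transversals the optimal dimension is $\lceil d/2\rceil$. The proof turns piercing points in Pl\"ucker space into piercing flats by comparing orders of magnitude in a non-Archimedean field. As applications, we show that the same dimension is the exact threshold for a fractional Helly theorem and for weak $\eps$-nets for $k$-flats.
\end{abstract}

\maketitle

\section{Introduction}

By Helly's theorem \cite{Helly}, one can decide whether finitely many convex sets in $\R^d$ have a common point by inspecting them $d+1$ at a time. Geometric transversal theory grew out of Vincensini's attempt \cite{Vincensini} to do the same for \emph{$k$-transversals}, that is, for $k$-dimensional affine subspaces ($k$-flats) meeting every member of a family. Santal\'o \cite{Santalo} showed that the direct analogue is false. The underlying question remained: what can be said about a family of convex sets if its small subfamilies have $k$-transversals?

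One line of work strengthens the hypothesis. It led to the theorem of McGinnis \& Sadovek \cite{MS}, who solved a problem of Goodman \& Pollack \cite{GP} by characterizing the families that have a $k$-transversal; see \cite{Sadovek} for colorful versions. Their criterion tests subfamilies of size at most $(k+1)(d-k)+1$, but it tests all of them against a single map from the whole family to $\R^k$. The existence of $k$-transversals to small subfamilies does not provide such a map.

A second line of work keeps the hypothesis local and allows several flats in the conclusion. A collection of flats \emph{pierces} a family if every member meets one of the flats. A family has the \emph{$(p,q)$-property for $k$-flats} if among any $p$ of its members some $q$ have a $k$-transversal. Members of families are always assumed to be nonempty.

\begin{theorem}[Alon--Kleitman \cite{AKl} for $k=0$, Alon--Kalai \cite{AKa} for $k=d-1$]\label{thm:classical}
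Let $k\in\{0,d-1\}$ and $p\ge q\ge d+1$. There is a constant $C=C(p,d)$ such that every finite family of convex sets in $\R^d$ with the $(p,q)$-property for $k$-flats can be pierced by $C$ flats of dimension $k$.
\end{theorem}

In intermediate dimensions this statement fails. Alon, Kalai, Matou\v{s}ek \& Meshulam \cite{AKMM} constructed, for every $q\ge3$, arbitrarily large families of convex sets in $\R^3$ in which any $q$ members have a line transversal and no $q+4$ do. Cheong, Goaoc \& Holmsen \cite{CGH} showed that there are no weak $\eps$-nets for lines either, which disproved a conjecture of B\'ar\'any \cite[Conjecture 7.8]{BK}. Positive results are known under additional assumptions, for instance for semialgebraic sets of bounded complexity \cite{MatVC}, for balls and fat sets \cite{JP}, and for pairwise intersecting sets in $\R^3$ \cite{Rubin}. Portal \& Rubin \cite{PR} proved an approximate version for flats that split point sets. For arbitrary convex sets, one can project to $\R^{k+1}$ and apply Theorem \ref{thm:classical} to obtain boundedly many piercing \emph{hyperplanes}. To our knowledge, no smaller dimension was known to suffice for any $0<k<d-1$, however large $q$ is.

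The main result of this paper determines the correct dimension for all $k$ and $d$.

\begin{theorem}\label{thm:main}
Let $0\le k<d$ and $p\ge q\ge (k+1)(d-k)+1$ be integers. There is a constant $C=C(p,k,d)$ such that every finite family of convex sets in $\R^d$ with the $(p,q)$-property for $k$-flats can be pierced by $C$ flats of dimension
\[
    \left\lceil \frac{kd}{k+1}\right\rceil .
\]
\end{theorem}

For $k=0$ and $k=d-1$ this is exactly Theorem \ref{thm:classical}, including the bound on $q$. The piercing flats have codimension at least two as soon as $d\ge 2k+2$. The first new case says that if every seven members of a finite family of convex sets in $\R^4$ have a line transversal, then boundedly many two-dimensional planes pierce the family.

The dimension cannot be lowered, even if $p=q$ is arbitrarily large and the sets are disjoint.

\begin{theorem}\label{thm:lower}
Let $1\le k<d$. There is a constant $T=T(d)$ such that for all $m\ge q\ge1$ there are $m$ pairwise disjoint convex polytopes in $\R^d$, every $q$ of which have a $k$-transversal, while no flat of dimension less than $kd/(k+1)$ meets more than $(q+1)T$ of them.
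\end{theorem}

The two ingredients of the Alon--Kleitman theorem, the fractional Helly theorem and the weak $\eps$-net theorem, have the same threshold.

\begin{theorem}\label{thm:equiv}
Let $0\le k<d$, $0\le t<d$ and $q\ge(k+1)(d-k)+1$ be integers. The following statements about $\R^d$ are equivalent.
\begin{enumerate}
\item[(a)] $t\ge kd/(k+1)$.
\item[(b)] For every $p\ge q$ there is a $C$ such that every finite family of convex sets with the $(p,q)$-property for $k$-flats can be pierced by $C$ flats of dimension $t$.
\item[(c)] For every $\alpha>0$ there is a $\beta>0$ such that, given $n\ge q$ convex sets of which at least $\alpha\binom nq$ subfamilies of size $q$ have a $k$-transversal, some $t$-flat meets at least $\beta n$ of the sets.
\item[(d)] For every $\eps>0$ there is a $C$ such that, given a nonempty finite set $\LL$ of $k$-flats, some $C$ flats of dimension $t$ pierce all convex sets that meet at least $\eps|\LL|$ members of $\LL$.
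\end{enumerate}
When these statements hold, the constant in {\rm(d)} can be bounded by a polynomial in $1/\eps$.
\end{theorem}

\subsection*{Overview}

In Section \ref{sec:plucker}, we represent $k$-flats by their Pl\"ucker vectors and run the Alon--Kleitman method in the ambient linear space. This produces piercing points, but they need not represent flats.

In Section \ref{sec:main}, we convert such points into flats and prove Theorem \ref{thm:main}. The dimension comes from the following observation. The $d+1$ homogeneous coordinates of a point on a $k$-flat fall into $k+1$ groups, and within each group their ratios agree, up to bounded factors, with ratios of Pl\"ucker coordinates of the flat. The largest group supplies $\lfloor d/(k+1)\rfloor$ linear equations. To make the bounded factors harmless, we choose coordinates of different orders of magnitude in a nonstandard extension of $\R$. This is a compactness argument, and it gives no explicit value for $C$.

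Section \ref{sec:lower} contains an explicit construction that proves Theorem \ref{thm:lower}. In Section \ref{sec:applications}, we deduce Theorem \ref{thm:equiv}.

\section{The Alon--Kleitman method in Pl\"ucker space}\label{sec:plucker}

In this section, we recall the classical tools and adapt them to $k$-flats. We write $[n]=\{1,\dots,n\}$, fix $0\le k<d$, and set
\[
 r=k+1,\quad c=\Big\lfloor \frac dr\Big\rfloor,\quad \ell=d-c=\Big\lceil\frac{kd}{k+1}\Big\rceil,\quad N=(k+1)(d-k),\quad D=\binom{d+1}{r}.
\]
All constants may depend on $k$ and $d$. It suffices to prove Theorem \ref{thm:main} for the smallest admissible $q$, so in Sections \ref{sec:plucker} and \ref{sec:main} we take $q=N+1$.

All random objects below take finitely many values. We state the next two theorems in weighted form, which follows from the usual form by repeating sets or points.

\begin{theorem}[Katchalski--Liu \cite{KL}]\label{thm:KL}
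For every $\alpha>0$ there is a $\beta=\beta(\alpha,D)>0$ with the following property. If $D+1$ independent copies of a random convex set $G\subseteq\R^D$ have a common point with probability at least $\alpha$, then some point belongs to $G$ with probability at least $\beta$.
\end{theorem}

\begin{theorem}[Alon--B\'ar\'any--F\"uredi--Kleitman \cite{ABFK}]\label{thm:ABFK}
Every finitely supported probability measure on $\R^D$ has a \emph{weak $\eps$-net}, that is, a set meeting all convex sets of measure at least $\eps$, whose size is bounded in terms of $\eps$ and $D$.
\end{theorem}

For $x\in\R^d$ let $\hat x=(1,x)\in\R^{d+1}$. A $k$-flat is \emph{nonvertical} if it is the graph of an affine map $\R^k\to\R^{d-k}$. A suitable rotation makes any finitely many $k$-flats nonvertical. A nonvertical flat $L_u$ is given by a $(d-k)\times r$ matrix $u\in\R^N$, in such a way that $x\in L_u$ if and only if $\hat x$ lies in the column space $\hat L_u$ of $\left(\begin{smallmatrix}I_r\\ u\end{smallmatrix}\right)$. The exterior product of these columns is the Pl\"ucker vector
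\[
    \omega(u)\in{\textstyle\bigwedge^r}\R^{d+1}=\R^D .
\]
The map $\omega$ is polynomial of degree at most $r$. For $K\subseteq\R^d$ we put
\[
    \Omega(K)=\{\omega(u): L_u\cap K\neq\emptyset\}\subseteq\R^D .
\]
This set is usually not convex, and we will need more than a point in its convex hull.

\begin{definition}\label{def:pierce}
Let $m\ge 1$. A set $X\subseteq\R^D$ \emph{$m$-pierces} a set $\Omega\subseteq\R^D$ if, whenever $\Omega$ is covered by $m$ convex sets, one of these sets contains a point of $X$.
\end{definition}

The property is preserved when $X$ is enlarged or $m$ is decreased.

We first show that the number $D+1$ in Theorem \ref{thm:KL} drops to $N+1$ if the intersections occur on the image of $\omega$. The proof follows the strategy of B\'ar\'any \& Matou\v{s}ek \cite{BM} for convex lattice sets (see also \cite{HP}), combined with a count of sign patterns as in \cite{MatVC}.

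\begin{lemma}\label{lem:variety}
For every $\alpha>0$ there is a $\beta>0$ with the following property. If $q$ independent copies of a random convex set $G\subseteq\R^D$ have a common point in $\omega(\R^N)$ with probability at least $\alpha$, then some point of $\R^D$ belongs to $G$ with probability at least $\beta$.
\end{lemma}

\begin{proof}
We claim that there is an integer $s$ such that for every map $z\colon[s]^q\to\omega(\R^N)$ there is a $j\in[q]$ for which some $D+1$ of the polytopes
\[
    P_{j,i}=\conv\{z(I): I\in[s]^q,\ I_j=i\},\qquad i\in[s],
\]
have a common point.

Suppose that $z$ is a counterexample. For $j\in[q]$ and $S=\{i_0<\dots<i_D\}\subseteq[s]$, strictly separate $P_{j,i_0}\times\dots\times P_{j,i_D}$ from the diagonal of $(\R^D)^{D+1}$. This gives affine functions $h_{j,S,0},\dots,h_{j,S,D}$ on $\R^D$ with sum zero such that $h_{j,S,a}>0$ on $P_{j,i_a}$.

Given subsets $Y_1,\dots,Y_q\subseteq[s]$ of size $D+2$, let $I=(\min Y_1,\dots,\min Y_q)$ and $S_j=Y_j\setminus\{\min Y_j\}$. Color $(Y_1,\dots,Y_q)$ by a vector $(a_1,\dots,a_q)$ such that $h_{j,S_j,a_j}(z(I))\le0$ for all $j$. Let $n$ be given. If $s$ is large enough, the product Ramsey theorem \cite{GRS} provides sets $H_1,\dots,H_q\subseteq[s]$ of size $(n+1)(D+1)$ such that all tuples with $Y_j\subseteq H_j$ for every $j$ have the same color $(a_1,\dots,a_q)$.

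Cut $H_j$ into consecutive parts $S_{j,1},\dots,S_{j,n+1}$ of size $D+1$, and put $h_{j,t}=h_{j,S_{j,t},a_j}$ for $t\in[n]$. For $g\in[n]^q$, let the $j$th coordinate of $I(g)\in[s]^q$ be the element in position $a_j$ of $S_{j,g_j}$, where positions are counted from $0$. Then $h_{j,t}(z(I(g)))$ is positive for $t=g_j$. It is nonpositive for $t>g_j$, as we see by taking $Y_j=\{I(g)_j\}\cup S_{j,t}$ and $Y_l=\{I(g)_l\}\cup S_{l,n+1}$ for $l\ne j$. So these signs determine $g$, and the $qn$ polynomials $h_{j,t}\circ\omega$ have at least $n^{N+1}$ sign patterns. But $O(n)$ polynomials of bounded degree in $N$ variables have only $O(n^N)$ sign patterns \cite[Section 6.2]{MatBook}. Taking $n$ large proves the claim.

Now take independent copies $G_{j,i}$ of $G$, for $j\in[q]$ and $i\in[s]$. By Jensen's inequality, applied once for each $j$, with probability at least $\alpha^{s^q}$ every one of the sets $G_{1,I_1}\cap\dots\cap G_{q,I_q}$, $I\in[s]^q$, contains a point $z(I)\in\omega(\R^N)$. In that event $P_{j,i}\subseteq G_{j,i}$ for all $j$ and $i$. By the claim and the union bound, $D+1$ independent copies of $G$ intersect with probability at least $\alpha^{s^q}/\big(q\binom{s}{D+1}\big)$. Theorem \ref{thm:KL} completes the proof.
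\end{proof}

We call an ordered $q$-tuple of sets in $\R^d$, with repetitions allowed, \emph{good} if it has a nonvertical $k$-transversal. The next proposition is proved by the duality argument of \cite{AKl}, applied to unions of convex sets as in \cite{AKa}.

\begin{proposition}\label{prop:points}
For every $\alpha>0$ and $m\ge1$ there is a number $b$ such that the following holds for every finite family $\F$ of convex sets in $\R^d$.
\begin{enumerate}
\item[(i)] Suppose that for every probability distribution on $\F$, a tuple of $q$ independent samples is good with probability at least $\alpha$. Then some set $X\subseteq\R^D$ of at most $b$ points $m$-pierces $\Omega(K)$ for all $K\in\F$.
\item[(ii)] There is always a set $X\subseteq\R^D$ of at most $b$ points such that the members $K\in\F$ for which $X$ does not $m$-pierce $\Omega(K)$ form at most $\alpha|\F|^q$ good tuples.
\end{enumerate}
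\end{proposition}

\begin{proof}
Choose a finite set $A\subseteq\omega(\R^N)$ that contains a point of $\Omega(K_1)\cap\dots\cap\Omega(K_q)$ for every good tuple $(K_1,\dots,K_q)\in\F^q$. A \emph{cover} for $K$ is a set $U\supseteq A\cap\Omega(K)$, presented as the union of $m$ convex hulls of subsets of $A$. There are finitely many covers. If $X$ meets every cover for $K$, then it $m$-pierces $\Omega(K)$, because convex sets $G_1,\dots,G_m$ covering $\Omega(K)$ give the cover $\bigcup_i\conv(A\cap G_i)$.

Let $\beta$ be given by Lemma \ref{lem:variety} for $\alpha m^{-q}$. Consider a random pair $(K,U)$, where $K\in\F$ and $U$ is a cover for $K$. Applying the lemma to a uniformly chosen one of the $m$ pieces of $U$, we obtain:
\begin{itemize}
\item[$(*)$] if $q$ independent copies of $K$ form a good tuple with probability at least $\alpha$, then some point belongs to $U$ with probability at least $\beta$.
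\end{itemize}
The covers divide $\R^D$ into finitely many classes of points, so the minimax theorem is available in what follows.

(i) Here $(*)$ applies to every distribution on pairs. By the minimax theorem, some finitely supported probability measure on $\R^D$ gives mass at least $\beta$ to every cover for every member of $\F$. Take $X$ to be a weak $(\beta/m)$-net for this measure.

(ii) Start with $X=\emptyset$, and let $\HH$ consist of the members $K$ for which $X$ does not $m$-pierce $\Omega(K)$. Suppose that $\HH$ has more than $\alpha|\F|^q$ good tuples. Then $|\HH|\ge\alpha|\F|$, and $(*)$ applies whenever $K$ is uniform in $\HH$. Consider the game in which one player chooses a cover $U_K$ for each $K\in\HH$, the other chooses a point, and the payoff is the proportion of $K\in\HH$ for which $U_K$ contains the point. By $(*)$ and the minimax theorem, there is a finitely supported probability measure $\mu$ such that the average of $\mu(U_K)$ is at least $\beta$ for every choice of covers. Choosing each $U_K$ of least measure, we see that for at least $\beta|\HH|/2$ members of $\HH$ all covers have measure at least $\beta/2$. Adding a weak $(\beta/2m)$-net for $\mu$ to $X$ removes these members from $\HH$. The process stops after at most $2/(\alpha\beta)$ rounds.
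\end{proof}

\section{The main result}\label{sec:main}

The following theorem carries us back from Pl\"ucker space to $\R^d$. All of our positive results depend on it.

\begin{theorem}\label{thm:descent}
For every function $b\colon\NN\to\NN$ there is an integer $C$ with the following property. Let $X_1,X_2,\ldots\subseteq\R^D$ satisfy $|X_m|\le b(m)$ for all $m$. Then there are at most $C$ flats of dimension $\ell$ that pierce all convex sets $K\subseteq\R^d$ such that
\[
    X_m \text{ $m$-pierces } \Omega(K)\qquad\text{for every } m\le C.
\]
\end{theorem}

We work in a $(2^{\aleph_0})^+$-saturated nonstandard universe; see \cite{LW}. Its field $\sR$ of hyperreal numbers is real closed, and we use three standard facts.
\begin{itemize}
\item \emph{Transfer:} a true statement about real numbers, sets and functions, with bounded quantifiers, remains true for hyperreal numbers and internal sets and functions.
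\item A set defined by such a statement from finitely many internal parameters is internal.
\item \emph{Saturation:} a family of at most $2^{\aleph_0}$ internal sets with the finite intersection property has a common element. Equivalently, a covering of an internal set by at most $2^{\aleph_0}$ internal sets has a finite subcovering.
\end{itemize}
Flats, convexity and $\Omega(K)$ are now understood over $\sR$. The word \emph{finite} keeps its ordinary meaning.

Two nonzero elements $a,a'\in\sR$ have the same \emph{magnitude} if $|a/a'|$ and $|a'/a|$ are both bounded by an ordinary integer. We write $\mg a$ for the magnitude of $a$, and put $\mg0=0$. The nonzero magnitudes form a linearly ordered multiplicative group. We have $\mg{a+a'}\le\max(\mg a,\mg{a'})$, with equality if $\mg a\ne\mg{a'}$ or if $a,a'\ge0$. If $\mg a=\mg{a'}\neq0$, then $\mg{a-\tau a'}<\mg a$ for some $\tau\in\R$. For a subfield $M\subseteq\sR$, let $\Gamma_M$ be the group of magnitudes of its nonzero elements.

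The next lemma is a version of a known fact from valuation theory, the existence of separated bases over maximal valued fields; see Baur \cite{Baur}. We include a proof.

\begin{lemma}\label{lem:field}
Every countable set $Y\subseteq\sR$ is contained in a field $M$, with $\R\subseteq M\subseteq\sR$ and $|M|=2^{\aleph_0}$, such that every finite-dimensional $M$-linear subspace of $\sR$ has a basis $e_1,\dots,e_t$ satisfying
\begin{equation}\label{eq:separated}
    \mg{e_i/e_j}\notin\Gamma_M\qquad\text{for } i\ne j.
\end{equation}
\end{lemma}

\begin{proof}
The ring $\R[Y]$ has countable dimension over $\R$, and nonzero elements of distinct magnitudes are linearly independent over $\R$. Hence $\Gamma_{\R(Y)}$ is countable. So is the group $\Delta$ of all magnitudes having a positive power in $\Gamma_{\R(Y)}$. By Zorn's lemma, there is a maximal subfield $M\supseteq\R(Y)$ of $\sR$ with $\Gamma_M\subseteq\Delta$.

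If $a\neq 0$ is algebraic over $M$, then two nonzero terms of its minimal equation have the same magnitude, so $\mg a\in\Delta$. By maximality, $M$ is algebraically closed in $\sR$, and is therefore real closed. The positive elements of $M$ are covered by countably many intervals of the form $[\gamma,2\gamma)$. Color each pair $\{a,a'\}\subseteq M$ by one such interval containing $|a-a'|$. There is no monochromatic triangle, so the Erd\H{o}s--Rado theorem $(2^{\aleph_0})^+\to(\aleph_1)^2_{\aleph_0}$ (see \cite{Jech}) gives $|M|\le2^{\aleph_0}$.

Next, every $a\in\sR$ has a \emph{best approximation} in $M$, meaning an element $b\in M$ that minimizes $\mg{a-b}$. To see this, let $a\notin M$. By maximality, some nonzero element of $M[a]$ has magnitude outside $\Delta$. It is a product of a constant from $M$ and factors $a-b$ and $(a-b)^2+(b')^2$ with $b,b'\in M$. Hence $\mg{a-b}\notin\Delta$ for some $b\in M$. For every $b'\in M$ we then have $\mg{b-b'}\ne\mg{a-b}$, and so $\mg{a-b'}\ge\mg{a-b}$.

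We construct the basis one element at a time. Suppose that the nonzero elements $e_1,\dots,e_t$ satisfy \eqref{eq:separated}, let $V$ be their $M$-span, and let $y\notin V$. Note that $\mg{\sum_j a_je_j}=\max_j\mg{a_je_j}$ for $a_j\in M$. It suffices to find $v\in V$ minimizing $\mg{y-v}$, since we can then take $e_{t+1}=y-v$. Indeed, if $\mg{y-v}=\mg{ae_j}$ with $a\in M$, then adding a suitable real multiple of $ae_j$ to $v$ would decrease $\mg{y-v}$.

Assume that $S=\{\mg{y-v}:v\in V\}$ has no least element. Whenever $\mg{y-v'}<\mg{y-v}$, we have $\mg{y-v}=\mg{v'-v}\in\bigcup_j\Delta\mg{e_j}$. Thus $S$ is countable, and we can choose elements $v_i=\sum_ja_{i,j}e_j\in V$, for $i\in\NN$, such that the sequence $\mg{y-v_i}$ is strictly decreasing and has no lower bound in $S$. For $i'>i$,
\[
    \mg{(a_{i',j}-a_{i+1,j})e_j}\le\mg{v_{i'}-v_{i+1}}<\mg{y-v_i}.
\]
So for each fixed $j$ the intervals $\{a\in\sR: |(a-a_{i+1,j})e_j|\le|y-v_i|\}$, $i\in\NN$, have the finite intersection property. By saturation they have a common point $a_j$. Let $b_j$ be a best approximation of $a_j$ in $M$. Then
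\[
    \mg{(b_j-a_{i+1,j})e_j}\le\mg{(a_j-a_{i+1,j})e_j}\le\mg{y-v_i}.
\]
Hence $v=\sum_jb_je_j\in V$ satisfies $\mg{y-v}\le\mg{y-v_i}$ for all $i$, a contradiction.
\end{proof}

A flat or a polyhedron is \emph{defined over $M$} if it is given by finitely many linear equations or inequalities with coefficients in $M$. The following proposition is the geometric core of the paper. Its first step is in the spirit of the theory of tropical linear spaces \cite{Speyer}, and its third step resembles arguments used for stair-convexity \cite{BMN}.

\begin{proposition}\label{prop:core}
Let $M$ be a field as in Lemma \ref{lem:field}, and let $K\subseteq\sR^d$ be an internal convex set that misses every $\ell$-flat defined over $M$. Then $\Omega(K)$ is covered by finitely many internal convex sets that are disjoint from $M^D$.
\end{proposition}

\begin{proof}
Fix $\omega=\omega(u)\in\Omega(K)$ and a point $x\in K\cap L_u$. We will construct an internal convex set $G$ that contains $\omega$, is disjoint from $M^D$, and is specified by $K$ together with finitely many elements of $M$. There are at most $2^{\aleph_0}$ sets of this form, so the proposition will follow by saturation.

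Regard $M^{d+1}$ as the space of linear forms on $\sR^{d+1}$ with coefficients in $M$. Apply Lemma \ref{lem:field} to the image of the $M$-linear map $\xi\mapsto\xi(\hat x)$, lift the resulting basis, and add a basis of the kernel. After changing signs, we obtain a basis $\xi_0,\dots,\xi_d$ of $M^{d+1}$ and a partition $\{0,\dots,d\}=Z\sqcup J$, with $J\ne\emptyset$, such that $\xi_j(\hat x)=0$ for $j\in Z$, $\xi_j(\hat x)>0$ for $j\in J$, and
\begin{equation}\label{eq:xi}
    \mg{\xi_i(\hat x)/\xi_j(\hat x)}\notin\Gamma_M\qquad\text{for distinct } i,j\in J.
\end{equation}

\smallskip
\emph{Step 1: comparing coordinates of $x$ with coordinates of $\omega$.}
Let $L'$ be the subspace of $\hat L_u$ on which all $\xi_j$ with $j\in Z$ vanish. It contains $\hat x$, so its dimension $r'$ satisfies $1\le r'\le r$. Choose $Z_0\subseteq Z$ of size $r-r'$ such that the forms $\xi_j$, $j\in Z_0$, cut out $L'$ in $\hat L_u$.

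The forms $\eta_j=\xi_j/\xi_j(\hat x)$, $j\in J$, span the dual of $L'$. Choose $B\subseteq J$ of size $r'$ for which the determinant of $(\eta_i)_{i\in B}$, in a fixed basis of $L'$, has the largest absolute value. By Cramer's rule, for each $j\in J$ we have
\[
    \eta_j=\sum_{i\in B}a_{ji}\eta_i\quad\text{on } L',\qquad\text{with } |a_{ji}|\le1 .
\]
Evaluating at $\hat x$ gives $\sum_{i\in B}a_{ji}=1$, so $a_{ji}\ge1/r$ for some $i\in B$. By the pigeonhole principle, there are $i_0\in B$ and $E\subseteq J$ with $|E|\ge|J|/r$ such that $1/r\le a_{ji_0}\le1$ for all $j\in E$. Since $|Z|+|E|\ge(d+1)/r>c$, we have
\begin{equation}\label{eq:count}
    |Z|+|E|-1\ge c .
\end{equation}

Let $\psi$ be the exterior product of the $r-1$ forms $\xi_i$ with $i\in Z_0\cup(B\setminus\{i_0\})$. The forms indexed by $Z_0\cup B$ restrict to a basis of the dual of $\hat L_u$. Hence $\theta=(\psi\wedge\eta_{i_0})(\omega)$ is nonzero, and after changing the sign of $\psi$ we may assume that $\theta>0$. On $\hat L_u$, the form $\eta_j-\sum_{i\in B}a_{ji}\eta_i$ is a linear combination of the forms indexed by $Z_0$. Therefore $(\psi\wedge\eta_j)(\omega)=a_{ji_0}\theta$. Consider the linear map
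\[
    f=(\psi\wedge\xi_j)_{j\in E}\colon\ \sR^D\longrightarrow\sR^E .
\]
Its coefficients lie in $M$, and the point $w=f(\omega)$ has coordinates
\begin{equation}\label{eq:w}
    w_j=a_{ji_0}\,\theta\,\xi_j(\hat x),\qquad j\in E.
\end{equation}

\smallskip
\emph{Step 2: a cone without points over $M$.}
Let $Q$ be the set of all vectors in $\sR^E$ with positive coordinates that have the form
\[
    \big(\tau\,\xi_j(\hat v)\big)_{j\in E},\qquad\text{where } \tau>0,\ v\in K,\text{ and } \xi_j(\hat v)=0 \text{ for all } j\in Z .
\]
This set is internal. It is closed under positive linear combinations because $K$ is convex. Moreover,
\begin{equation}\label{eq:Q}
    Q\cap M^E=\emptyset .
\end{equation}
Indeed, let $y\in Q\cap M^E$ and fix $j_0\in E$. The equations $\xi_j(\hat v)=0$ for $j\in Z$, and $\xi_j(\hat v)/y_j=\xi_{j_0}(\hat v)/y_{j_0}$ for $j\in E\setminus\{j_0\}$, are linearly independent, have coefficients in $M$, and have a solution $v\in K$. By \eqref{eq:count} we can select $c$ of them. These define an $\ell$-flat over $M$ that meets $K$, contrary to the hypothesis.

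We enlarge $Q$ to the internal convex set
\[
    Q'=\{z\in\sR^E: \text{there is } y\in Q \text{ with } y_j/r\le z_j\le y_j\text{ for all } j\in E\}.
\]
By \eqref{eq:w}, it contains $w$.

\smallskip
\emph{Step 3: some polyhedron $P\ni w$ defined over $M$ satisfies $P\cap Q'\cap M^E=\emptyset$.}
Suppose not, and put $\lambda=3r(d+1)$. If $z\in Q'\cap M^E$, then by \eqref{eq:xi} and \eqref{eq:w} the positive numbers $w_j/z_j$ have pairwise distinct magnitudes. They induce a linear order on $E$, and $w$ lies in the polyhedron
\[
    P(z)=\big\{y\in\sR^E:\ y_j/z_j\ge\lambda^2y_i/z_i\ \text{ whenever } w_j/z_j>w_i/z_i\big\},
\]
which is defined over $M$. By our assumption, we can successively choose $z^1,z^2,\ldots\in Q'\cap M^E$ with $z^t\in P(z^s)$ for all $s<t$. Pass to a subsequence whose members all induce the same order, and label $E=\{1,\dots,e\}$ increasingly in that order. The ratios $\rho^t_j=z^t_{j+1}/z^t_j$ then satisfy
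\[
    \rho^t_j\ge\lambda^2\rho^s_j\qquad\text{for } s<t \text{ and } 1\le j<e .
\]

Define $y\in M^E$ by $y_1=1$ and $y_{j+1}=\lambda\rho^j_jy_j$. Fix $t\in[e]$. The quotient of $z^t_{j+1}/y_{j+1}$ by $z^t_j/y_j$ equals $\rho^t_j/(\lambda\rho^j_j)$. This is at least $\lambda$ for $j<t$ and at most $1/\lambda$ for $j\ge t$. Hence $z^t_j/y_j\le\lambda^{-1}z^t_t/y_t$ for all $j\ne t$. Rescaling a point of $Q$ that witnesses $z^t\in Q'$, we obtain $y^t\in Q$ with
\[
    y^t_t=y_t,\qquad 0<\frac{y^t_j}{y_j}\le\frac r\lambda=\frac1{3(d+1)}\quad\text{for } j\ne t .
\]
Thus the matrix $(y^t_j/y_j)_{j,t\in[e]}$ equals $I+A$, where $A$ is nonnegative and has row sums at most $1/3$. Such a matrix is invertible. The solution of $(I+A)\mu=(1,\dots,1)$ satisfies $\max_t|\mu_t|\le3/2$, and consequently $\mu_t\ge1/2$ for every $t$. So $y=\sum_t\mu_ty^t$ lies in $Q$, which contradicts \eqref{eq:Q}.

\smallskip
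With $P$ as in Step 3, let $G=f^{-1}(P\cap Q')$. This set is internal and convex, and it contains $\omega$. It is disjoint from $M^D$ because $f(M^D)\subseteq M^E$. Finally, it is specified by $K$, the index sets $Z$ and $E$, and the coefficients of $\xi_0,\dots,\xi_d$, $f$ and $P$, all of which lie in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Suppose that the assertion fails for some function $b$ and every $C\in\NN$. By transfer, it fails for an infinite hyperinteger $C$ and an internal sequence $(X_m)$. For $m\in\NN$, the set $X_m$ has at most $b(m)$ elements. Lemma \ref{lem:field} therefore gives a field $M$ with $X_m\subseteq M^D$ for all $m\in\NN$.

Let $\mathcal K$ be the internal family of all internal convex sets $K\subseteq\sR^d$ such that $X_m$ $m$-pierces $\Omega(K)$, in the internal sense, for every $m\le C$. Since $C$ is infinite, no finite collection of $\ell$-flats pierces $\mathcal K$. There are only $2^{\aleph_0}$ flats defined over $M$, so by saturation a single $K\in\mathcal K$ misses all $\ell$-flats defined over $M$. By Proposition \ref{prop:core}, there is an $m\in\NN$ such that $\Omega(K)$ is covered by $m$ internal convex sets disjoint from $M^D$. Then $X_m$ does not $m$-pierce $\Omega(K)$, a contradiction.
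\end{proof}

From now on we work over $\R$ again.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\F$ have the $(p,q)$-property for $k$-flats. After a rotation, every tuple in $\F^q$ that has a $k$-transversal is good. Any sequence of $pq$ members of $\F$ has $p$ distinct terms or $q$ equal terms, so some $q$ of its terms form a good tuple. By the union bound, the hypothesis of Proposition \ref{prop:points}(i) holds with $\alpha=1/\binom{pq}{q}$. For every $m$, we obtain a set $X_m$ that $m$-pierces $\Omega(K)$ for all $K\in\F$, of size at most some $b(m)$ depending only on $m,p,k,d$. Theorem \ref{thm:descent} now provides the required flats.
\end{proof}

\section{Optimality of the dimension}\label{sec:lower}

Throughout this section, $1\le k<d$. We realize an arbitrary set system by $k$-flats and convex sets so that a flat of dimension $\ell-1$ is essentially no more useful than a bounded number of the given $k$-flats. The construction uses rapidly growing coordinates, as in \cite{BMN}, but on two separate scales. For $k=1$ and $d=3$, our flats are rulings of a hyperbolic paraboloid, as in \cite{CGH}.

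\begin{proposition}\label{prop:construction}
There is an integer $T=T(d)$ with the following property. For any nonempty sets $S_1,\dots,S_m\subseteq[n]$, there are distinct $k$-flats $L_1,\dots,L_n$ and pairwise disjoint convex polytopes $K_1,\dots,K_m$ in $\R^d$ such that:
\begin{enumerate}
\item[(i)] $K_v$ meets $L_i$ whenever $i\in S_v$;
\item[(ii)] for every $(\ell-1)$-flat $W$ there are sets $V_W\subseteq[m]$ and $I_W\subseteq[n]$, each of size at most $T$, such that $W$ meets $K_v$ only if $v\in V_W$ or $S_v\cap I_W\ne\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $v\in[m]$ and $i\in[n]$, set
\[
    A=4d^2n,\qquad g(v,i)=A^{(n+1)v+i},\qquad G=g(m,n),\qquad B=3d^2G .
\]
The open intervals $J_v=\big(A^{(n+1)v},A^{(n+1)(v+1)}\big)$ are pairwise disjoint, and $g(v,i)\in J_v$. Write each $h\in\{0,\dots,d\}$ as $h=rj+a$ with $0\le a\le k$, and say that $h$ lies in \emph{block} $j$. There are $c+1$ blocks, and $c+1\le d$. Define
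\[
    \pi_h(v,i)=jiB+a\,g(v,i),\qquad z(v,i)=\big(\exp\pi_1(v,i),\dots,\exp\pi_d(v,i)\big).
\]
With the convention $x_0=1$, let
\[
    L_i=\{x\in\R^d: x_{h+r}=\exp(iB)\,x_h\ \text{ for } 0\le h\le d-r\},\qquad K_v=\conv\{z(v,i):i\in S_v\}.
\]
The $L_i$ are distinct $k$-flats and $z(v,i)\in L_i$, which gives (i). The polytopes are disjoint because $\log x_1\in J_v$ on $K_v$.

Let $W$ be an $(\ell-1)$-flat. For each set $H\subseteq\{0,\dots,d\}$ of size $\ell+1$, fix a nontrivial linear relation $\sum_{h\in H}\alpha^H_hx_h=0$ that holds on $W$. Let $R$ be the set of numbers $\log|\alpha^H_h/\alpha^H_{h'}|$ formed from nonzero coefficients, and let $\Sigma$ be the set of sums of at most $d$ elements of $R$. Then $\Sigma=-\Sigma$, and $|\Sigma|$ is bounded in terms of $d$. Put
\begin{align*}
    V_W&=\{v\in[m]: J_v\cap\Sigma\ne\emptyset\},\\
    I_W&=\{i\in[n]: |jiB-\sigma|<B/2\text{ for some } j\in[d] \text{ and } \sigma\in\Sigma\}.
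\end{align*}
We have $|V_W|\le|\Sigma|$ and $|I_W|\le d|\Sigma|$, which determines $T$.

Suppose that $x=\sum_i\lambda_iz(v,i)$ lies in $W$, where the sum runs over a subset of $S_v$ and the $\lambda_i$ are positive with sum $1$. For $0\le h\le d$, let
\[
    y_h=\max_i\big(\log\lambda_i+\pi_h(v,i)\big),
\]
and let $i_h\in S_v$ attain the maximum. Then $y_h\le\log x_h\le y_h+\log n$. The difference $\delta_h(i)=\pi_{h+1}(v,i)-\pi_h(v,i)$ equals $g(v,i)$ or $iB-kg(v,i)$, according to whether $h$ and $h+1$ lie in the same block. In both cases it is strictly increasing in $i$. The definition of $y_h$ gives $\delta_h(i_h)\le y_{h+1}-y_h\le\delta_h(i_{h+1})$. It follows that $i_0\le i_1\le\dots\le i_d$, and that
\begin{equation}\label{eq:block}
    g(v,i_h)\le y_{h'}-y_h\le k\,g(v,i_{h'})\le kG\qquad\text{for } h<h' \text{ in the same block.}
\end{equation}

All $x_h$ are positive, so each relation $\sum_{h\in H}\alpha^H_hx_h=0$ has at least two nonzero terms. The absolute values of its two largest terms differ by a factor of at most $d$. Join their indices by an edge. This defines a simple graph on $\{0,\dots,d\}$, and
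\begin{equation}\label{eq:edge}
    \operatorname{dist}(y_{h'}-y_h,R)\le\log(dn)\le\frac{A}{4d}\qquad\text{for every edge } hh' .
\end{equation}
Every set of $\ell+1$ vertices contains an edge. So the graph has at most $\ell$ components, and it contains a forest with $d+1-\ell=c+1$ edges.

Contract each block to a point. The forest becomes a multigraph with $c+1$ vertices and $c+1$ edges, so it acquires a cycle, possibly of length one or two. Hence there is a cyclic sequence
\begin{equation}\label{eq:cycle}
    h_1,h_1',h_2,h_2',\dots,h_t,h_t',\qquad 1\le t\le c+1\le d,
\end{equation}
in which $h_s$ and $h_s'$ lie in the same block, these $t$ blocks are distinct, and the pairs $h_s'h_{s+1}$, with indices modulo $t$, are distinct edges of the forest. As the forest has no cycle, $h_s\neq h_s'$ for some $s$. We distinguish two cases.

\smallskip
\emph{Case 1: two terms $h<h'$ of \eqref{eq:cycle} in different blocks satisfy $i_h=i_{h'}$.}
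Call this index $i$. Then $y_{h'}-y_h=\pi_{h'}(v,i)-\pi_h(v,i)$ is within $kG$ of $jiB$ for some $j\in[d]$. Following \eqref{eq:cycle} from $h$ to $h'$ and using \eqref{eq:block} and \eqref{eq:edge}, we also see that $y_{h'}-y_h$ is within $A/4+dkG$ of an element of $\Sigma$. Since $A/4+(d+1)kG\le d^2G<B/2$, we conclude that $i\in S_v\cap I_W$.

\smallskip
\emph{Case 2: any two terms $h<h'$ of \eqref{eq:cycle} in different blocks satisfy $i_h<i_{h'}$.}
Let $\sigma=\sum_s(y_{h_s'}-y_{h_s})$. The differences around the whole cycle sum to zero, so by \eqref{eq:edge} the number $|\sigma|$ is within $A/4$ of an element of $\Sigma$. Consider the highest block with $h_s\ne h_s'$, and let $i=\min(i_{h_s},i_{h_s'})$. By \eqref{eq:block}, its term in $\sigma$ has absolute value at least $g(v,i)$, while every other term has absolute value at most $kg(v,i)/A$. Using \eqref{eq:block} once more for the upper bound, we get
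\[
    \tfrac12\,g(v,1)\le|\sigma|\le d^2g(v,n).
\]
Every number within $A/4$ of this range lies in $J_v$. Thus $v\in V_W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $n=\binom mq$ and identify $[n]$ with the set of $q$-element subsets of $[m]$. Apply Proposition \ref{prop:construction} with $S_v$ consisting of the subsets that contain $v$. Every $q$ of the polytopes have a $k$-transversal. Each index lies in exactly $q$ of the sets $S_v$, so an $(\ell-1)$-flat meets at most $T+qT$ polytopes. Every flat of dimension less than $kd/(k+1)$ is contained in an $(\ell-1)$-flat.
\end{proof}

\begin{remark}
The polytopes $K_1,\dots,K_m$ are separated by parallel hyperplanes, so every line meets them in an order consistent with their numbering. For $k=1$, an ordering condition of Hadwiger type therefore does not lower the dimension in Theorem \ref{thm:main}.
\end{remark}

\section{A fractional Helly theorem and weak nets for flats}\label{sec:applications}

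We now give two further applications of Theorem \ref{thm:descent}. The first shows that B\'ar\'any's conjecture on weak nets becomes true, for all $k$ and $d$, once the net is allowed to consist of $\ell$-flats.

\begin{theorem}\label{thm:nets}
There are constants $C$ and $s$, depending only on $k$ and $d$, such that for every nonempty finite set $\LL$ of $k$-flats in $\R^d$ and every $0<\eps\le1$, at most $C\eps^{-s}$ flats of dimension $\ell$ suffice to pierce all convex sets that meet at least $\eps|\LL|$ members of $\LL$.
\end{theorem}

\begin{proof}
We may assume that the members of $\LL$ are nonvertical. First let $\eps=1/2$. Let $X_m$ be a weak $(1/2m)$-net of bounded size for the uniform measure on their Pl\"ucker vectors. If $K$ meets at least half of $\LL$, then $X_m$ $m$-pierces $\Omega(K)$ for every $m$. Theorem \ref{thm:descent} gives a collection $\WW(\LL)$ of at most $C_0=C_0(k,d)$ flats of dimension $\ell$ that pierces all such convex sets $K$.

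For general $\eps$, we use the greedy argument of \cite{ABFK}. As $P$ ranges over intersections of at most $C_0$ closed halfspaces, the sets $\{u\in\R^N:L_u\cap P=\emptyset\}$ are semialgebraic of bounded complexity, so they form a system of bounded VC-dimension. By the $\eps$-net theorem \cite{HW} (see also \cite[Chapter 10]{MatBook}), there is an $s=s(k,d)$ such that at least half of the tuples in $\LL^s$ have the following property: every such $P$ that misses at least half of $\LL$ misses a member of the tuple.

Say that a collection of flats \emph{blocks} a tuple if it pierces all convex sets that meet every member of the tuple. Then $\WW(\LL)$ blocks every tuple with the above property. Otherwise, some polytope would meet all members of the tuple and miss all flats of $\WW(\LL)$. Separating it from each of these flats, we could enlarge it to an intersection $P$ of at most $C_0$ closed halfspaces that still misses them. This $P$ would miss at least half of $\LL$, a contradiction.

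Now start with the empty collection. Suppose that a convex set $K$ is not yet pierced and meets all flats of a set $\LL'\subseteq\LL$ with $|\LL'|\ge\eps|\LL|$. Then no tuple in $(\LL')^s$ is blocked yet. Adding $\WW(\LL')$ blocks at least $\eps^s|\LL|^s/2$ new tuples. The process therefore ends after at most $2\eps^{-s}$ rounds.
\end{proof}

\begin{theorem}\label{thm:fractional}
Let $q\ge(k+1)(d-k)+1$. For every $\alpha>0$ there is a $\beta>0$ such that the following holds. If $\F$ is a family of $n\ge q$ convex sets in $\R^d$, and at least $\alpha\binom nq$ of its subfamilies of size $q$ have a $k$-transversal, then some $\ell$-flat meets at least $\beta n$ members of $\F$.
\end{theorem}

\begin{proof}
By averaging, we may take $q=N+1$. Suppose that there are families $\F^\nu$, for $\nu\in\NN$, that satisfy the hypothesis while no $\ell$-flat meets more than $|\F^\nu|/\nu$ members of $\F^\nu$. After rotating, each $\F^\nu$ has at least $\alpha'|\F^\nu|^q$ good tuples, where $\alpha'=\alpha\,q!/q^q$. Put $\delta=\alpha'/(3q)$.

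Apply Proposition \ref{prop:points}(ii) with the parameters $1/j$ and $j$, for each $j\ge1$, and take unions. We obtain sets $X^\nu_1\subseteq X^\nu_2\subseteq\cdots$ with $|X^\nu_j|\le b(j)$, where $b$ does not depend on $\nu$, with the following property. If
\[
    \HH^\nu_{m,j}=\{K\in\F^\nu: X^\nu_j\text{ does not $m$-pierce }\Omega(K)\},
\]
then $\HH^\nu_{j,j}$ has at most $|\F^\nu|^q/j$ good tuples. The families $\HH^\nu_{m,j}$ increase with $m$ and decrease with $j$. Passing to a subsequence, we may assume that all limits $h_{m,j}=\lim_\nu|\HH^\nu_{m,j}|/|\F^\nu|$ exist. For each $m$, choose $j(m)$ such that
\[
    h_{m,j(m)}\le\inf_jh_{m,j}+\delta2^{-m}.
\]

Let $C$ be given by Theorem \ref{thm:descent} for the function $m\mapsto b(j(m))$. The members of $\F^\nu$ outside $\bigcup_{m\le C}\HH^\nu_{m,j(m)}$ can be pierced by $C$ flats of dimension $\ell$, so their proportion tends to zero. Fix an integer $J\ge\max(C,1/\delta,j(1),\dots,j(C))$. For $m\le C$ we have $\HH^\nu_{m,J}\subseteq\HH^\nu_{m,j(m)}\cap\HH^\nu_{J,J}$, and therefore
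\[
    \limsup_\nu\frac{|\HH^\nu_{m,j(m)}\setminus\HH^\nu_{J,J}|}{|\F^\nu|}\le h_{m,j(m)}-h_{m,J}\le\delta2^{-m}.
\]
Summing over $m\le C$ gives $h_{J,J}\ge1-\delta$. A good tuple either lies in $\HH^\nu_{J,J}$ or has a term outside it. Hence $\alpha'\le1/J+q\delta\le2\alpha'/3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
If (a) holds, then every $\ell$-flat is contained in a $t$-flat. So Theorems \ref{thm:main}, \ref{thm:fractional} and \ref{thm:nets} give (b), (c) and (d), the last with a polynomial bound.

If (a) fails, then $k\ge1$ and $t\le\ell-1$. Theorem \ref{thm:lower} shows that (b) and (c) fail. To see that (d) fails for $\eps=1/2$, let a positive integer $C$ be given and put $n=2CT$. Apply Proposition \ref{prop:construction} to a list $S_1,\dots,S_m$ in which each subset of $[n]$ of size $n/2$ occurs $CT+1$ times. Each $K_v$ meets at least half of the flats $L_i$. Given any $C$ flats $W$ of dimension $\ell-1$, some subset of size $n/2$ avoids all the sets $I_W$, and one of its occurrences $S_v$ has $v$ outside all the sets $V_W$. None of the $C$ flats meets this $K_v$.
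\end{proof}

\section{Concluding remarks}

\begin{itemize}
\item Our proof gives no explicit bound on the constant in Theorem \ref{thm:main}, nor on the exponent in Theorem \ref{thm:nets}. An effective proof of Theorem \ref{thm:descent} would supply both. We do not know whether $C(p,k,d)$ is polynomial in $p$ for all fixed $k$ and $d$.

\item We have determined the optimal dimension, but not the smallest admissible $q$. The bound in Theorem \ref{thm:main} is sharp for $k=0$ and $k=d-1$, and it can sometimes be lowered by projecting. For $1\le c'\le c$, applying the theorem to a projection of the family to $\R^{c'(k+1)}$ shows that $q\ge(k+1)(c'(k+1)-k)+1$ suffices for piercing by flats of codimension $c'$. Can the number seven for lines in $\R^4$ be reduced?

\item The characterization of McGinnis \& Sadovek \cite{MS} also holds for complex flats in $\mathbb C^d$. Step 3 in the proof of Proposition \ref{prop:core} uses the order of the field, and we leave open the problem of finding the optimal dimension for piercing by complex flats.
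\end{itemize}

\end{document}
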